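\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\title{On algebraic relations between solutions of the sixth Painlev\'e equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the algebraic relations between the non-classical solutions of sixth Painlev\'e equations, for all complex parameters outside the Picard family. We show that every dependence comes from two of the solutions, and that two solutions are dependent only when a B\"acklund transformation or the quartic folding relates them. We also allow algebraic changes of the independent variable, where we show that the known symmetries and the quadratic transformation account for every dependence. The proofs compare the eigenvalues of Dehn twists on the four-holed sphere.
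\end{abstract}

\section{Introduction}

Given $\kappa=(\kappa_0,\kappa_1,\kappa_2,\kappa_3)\in\C^4$, the sixth Painlev\'e equation is
\begin{align*}
q''={}&\frac12\Big(\frac1q+\frac1{q-1}+\frac1{q-t}\Big)q'^2-\Big(\frac1t+\frac1{t-1}+\frac1{q-t}\Big)q'\\
&+\frac{q(q-1)(q-t)}{2t^2(t-1)^2}\Big(\kappa_0^2-\kappa_1^2\frac{t}{q^2}+\kappa_2^2\frac{t-1}{(q-1)^2}+(1-\kappa_3^2)\frac{t(t-1)}{(q-t)^2}\Big).
\end{align*}
Each solution has a \emph{monodromy point} on an affine cubic surface
$$S_\kappa:\quad x^2+y^2+z^2+xyz=Ax+By+Cz+D,$$
and analytic continuation moves this point by the mapping class group of the four-holed sphere. We call a solution $q$ a \emph{transcendent} if $q$ and $q'$ are algebraically independent over $\C(t)$. The remaining solutions are algebraic or come from Riccati equations.

This paper asks which algebraic relations can hold between several transcendents and their derivatives. The question has three steps. First, one shows that a single transcendent satisfies no first order equation with coefficients in a larger differential field, unless it is algebraic over that field. Next, one shows that a dependence among many transcendents comes from a pair. Finally, one lists the dependent pairs.

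The first step is the irreducibility problem. Watanabe \cite{W} solved it for all $\kappa$. Cantat and Loray \cite{CL} later proved irreducibility in Malgrange's sense, outside the Picard family, from the dynamics on $S_\kappa$.

The second step is called geometric triviality in model theory. Nishioka \cite{Ni} settled it for the first Painlev\'e equation. Nagloo and Pillay \cite{NP1} settled it for the sixth equation when the parameters are algebraically independent over $\Q$. It fails for Picard's equation $\kappa=0$, whose solutions can be added on an elliptic curve. We say that $\kappa$ is of \emph{Picard type} if $S_\kappa$ is the Cayley cubic $(A,B,C,D)=(0,0,0,4)$. These are the B\"acklund transforms of $\kappa=0$.

The third step has also been studied for generic parameters. Nagloo \cite{Na}, following \cite{NP2}, proved that distinct solutions of a generic equation are independent. Freitag and Nagloo \cite{FN} showed that relations between generic equations come from B\"acklund transformations. At special parameters there are more relations, among them the quadratic transformations of Kitaev \cite{Ki} and Manin \cite{Ma} and the foldings classified by Tsuda, Okamoto and Sakai \cite{TOS}. Mazzocco and Vidunas \cite{MV} looked for others among polynomial maps of low degree between the cubics. To our knowledge, it was open whether the known list is complete, and whether the second step holds for every parameter that is not of Picard type.

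We carry out the last two steps for all such parameters. We also let the independent variables differ. Let $K$ be the function field of a compact Riemann surface, and let $t_0,\dots,t_n\in K$ be non-constant. Let $q_0,\dots,q_n$ be transcendents, each with its own parameter, and regard $q_j(t_j)$ and $q_j'(t_j)$ as germs at one point of the surface. The family is \emph{independent} if these $2n+2$ germs are algebraically independent over $K$. The main case is $K=\C(t)$ and $t_0=\dots=t_n=t$.

\begin{theorem}\label{pairs}
Let $q_0(t_0),\dots,q_n(t_n)$ be a dependent family of transcendents whose proper subfamilies are all independent. Then either all of the equations are of Picard type, or $n=1$ and neither is.
\end{theorem}

So pairwise independent transcendents that are not of Picard type are jointly independent. The transformations named in the next two theorems are recalled in Section \ref{trans}.

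\begin{theorem}\label{same}
Let $q(t)$ and $\tilde q(t)$ be transcendents that are not of Picard type. They are dependent if and only if, after interchanging them if necessary, one of the following holds.
\begin{enumerate}
\item[a)] $\tilde q$ is a B\"acklund transform of $q$.
\item[b)] Some B\"acklund transform $r$ of $q$ has parameter $(s,s,s,s)$, and $\tilde q$ is a B\"acklund transform of
$$\frac{(r^2-t)^2}{4r(r-1)(r-t)}.$$
\end{enumerate}
\end{theorem}

\begin{theorem}\label{diff}
Two transcendents $q_0(t_0)$ and $q_1(t_1)$ that are not of Picard type are dependent if and only if they are joined by a finite chain of B\"acklund, M\"obius and Landen transformations and their inverses.
\end{theorem}

For a single equation this gives the following.

\begin{corollary}\label{one}
Suppose that $\kappa$ is not of Picard type. If at most one of $A,B,C$ vanishes, then any finitely many distinct transcendents of the equation are independent over $\C(t)$. If exactly two vanish, each transcendent is dependent with exactly one other. If all three vanish, it is dependent with exactly three others.
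\end{corollary}

We say nothing new about relations that involve only Picard solutions, or only Riccati solutions.

The method comes from the work of Kuperberg and Ming \cite{KM} on TQFT representations, of which the surfaces $S_\kappa$ are classical limits. They diagonalize Dehn twists about crossing curves, use the fact that the eigenvalues are distinct to compare the resulting decompositions and to tell representations apart, and pass from pairs of representations to products by Goursat's lemma. We run a nonlinear version of this argument. A Dehn twist preserves a family of conics in $S_\kappa$, and its eigenvalues on the Laurent modes of a generic conic are distinct. An algebraic relation between solutions forces a coincidence between these eigenvalues. Comparing the coincidences for three crossing curves gives both the Goursat step and the list of pairs. The description of a twist on its conics is due to Goldman \cite{Go}, and is also the starting point of \cite{CL}. The use of irreducibility to control relations goes back to \cite{Ni,NP1}.

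Section 2 contains the background. Section 3 shows that a relation gives an unramified covering, and Section 4 studies one Dehn twist. Sections 5 and 6 prove Theorems \ref{pairs} and \ref{same}. Sections 7 and 8 prove Theorem \ref{diff}.

\section{Background}

\subsection{The surface $S_\kappa$}

Put $a_0=-2\cos\pi\kappa_0$, and $a_j=2\cos\pi\kappa_j$ for $j=1,2,3$. The coefficients of $S_\kappa$ are
$$A=a_1a_3+a_0a_2,\quad B=a_2a_3+a_0a_1,\quad C=a_1a_2+a_0a_3,\quad D=4-\sum a_j^2-a_0a_1a_2a_3 .$$
We write $F=x^2+y^2+z^2+xyz-Ax-By-Cz-D$. This polynomial is irreducible, and it is monic of degree two in each variable. In particular, any two of $x,y,z$ are independent functions on the surface.

An \emph{even sign change} multiplies $(x,y,z)$ and $(A,B,C)$ by the same signs $(\eps_1,\eps_2,\eps_3)$, where $\eps_1\eps_2\eps_3=1$. It maps one cubic of the family to another.

The fibers $x=\pm2$ are cut out by
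$$F(\pm2,y,z)=(y\pm z)^2-By-Cz+4\mp2A-D .$$
Such a fiber is a double line exactly when, for some $u\in\C$,
\begin{equation}\label{double}
B=\pm C=2u,\qquad D=4\mp2A-u^2 .
\end{equation}
Otherwise it is reduced. Both fibers are double only if $B=C=0$, $A=0$ and $D=4$. Thus \emph{on any cubic other than the Cayley cubic, at least one of the fibers $x=\pm2$ is reduced}. At a generic point of a reduced fiber, the surface is smooth and $x$ is part of a system of local coordinates.

\subsection{Mapping class group}

Let $s_x$ be the involution that exchanges the two roots of $F$ as a polynomial in $x$, and define $s_y,s_z$ likewise. The three Dehn twists act by
$$T_x=s_ys_z,\qquad T_y=s_zs_x,\qquad T_z=s_xs_y .$$
They generate the free group $\Gamma=\langle T_x,T_y,T_z\mid T_xT_yT_z=1\rangle$, which acts faithfully on every $S_\kappa$ \cite{El,CL}.

Write $x=2\cos\theta$ and $\lambda=e^{\ii\theta}$. For $x\neq\pm2$, the conic over $x$ has center
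$$(y_c,z_c)=\Big(\frac{2B-xC}{4-x^2},\ \frac{2C-xB}{4-x^2}\Big).$$
In the coordinates $w_\pm=(y-y_c)+\lambda^{\mp1}(z-z_c)$ its equation is $w_+w_-=P(x)/(4-x^2)$, where $P$ is a monic quartic. We call a value of $x$ \emph{regular} if it is neither $\pm2$ nor a root of $P$. Over regular values the surface is smooth, and $w=w_+$ identifies each conic with $\C^*$. A direct computation gives
\begin{equation}\label{twist}
x\circ T_x=x,\qquad w\circ T_x=\lambda^2w .
\end{equation}

A \emph{pencil} is a function $f$ of the form $x\circ\gamma$, $y\circ\gamma$ or $z\circ\gamma$ with $\gamma\in\Gamma$. It is the trace along a simple closed curve. The corresponding conjugate of $T_x$, $T_y$ or $T_z$ is denoted by $T_f$. What we have said about $x$ carries over to every pencil.

The Cayley cubic is parametrized by $(x,y,z)=-2(\cos u,\cos v,\cos(u+v))$, and $\Gamma$ acts linearly on $(u,v)$. So each of its pencils is $-2$ times the cosine of an integral linear form in $u$ and $v$.

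\subsection{The Painlev\'e flow}

Let $\mathbb T=\C\setminus\{0,1\}$. We use two published results.

\begin{theorem}[Okamoto \cite{O1}; Inaba, Iwasaki and Saito \cite{IIS2,IIS3}]\label{flow}
For every $\kappa$ there is a smooth family of irreducible algebraic surfaces $M\to\mathbb T$, with a regular algebraic vector field that lifts $d/dt$, such that the following hold.
\begin{enumerate}
\item[i)] The function field of $M$ is $\C(t,q,q')$, and the vector field is the sixth Painlev\'e equation.
\item[ii)] Every path in $\mathbb T$ lifts to a leaf from every initial point. Thus the leaves trivialize $M$ analytically over each disk in $\mathbb T$.
\item[iii)] For a base point $t_*$ and a choice of marking, the Riemann--Hilbert map $M_{t_*}\to S_\kappa$ is proper, surjective and holomorphic. It is biholomorphic over the smooth locus. The leaves over the singular points are Riccati solutions.
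\item[iv)] This map carries the holonomy of the leaves to the action of $\Gamma$, through an isomorphism $\pi_1(\mathbb T,t_*)\cong\Gamma$ that does not depend on $\kappa$. Small loops about $0,1,\infty$ correspond to conjugates of $T_x^{\pm1},T_y^{\pm1},T_z^{\pm1}$.
\end{enumerate}
\end{theorem}

The transcendents are the Zariski dense leaves. By (iii), a transcendent is determined by $\kappa$ and its monodromy point.

\begin{theorem}[Watanabe \cite{W}; see also \cite{NP1,FN}]\label{irr}
Let $q$ be a solution in a differential field that contains $\C(t)$, and suppose that $\C(t,q,q')$ has transcendence degree $2$ over $\C(t)$. Then $L(q,q')$ has transcendence degree $0$ or $2$ over $L$, for every differential subfield $L\supset\C(t)$.
\end{theorem}

\subsection{Transformations}\label{trans}

The \emph{B\"acklund transformations} are Okamoto's birational transformations that fix $t$. They form the extended affine Weyl group of type $D_4$. On monodromy points they act by even sign changes. Conversely, every even sign change from $S_\kappa$ to $S_{\tilde\kappa}$, including the identity, is induced by a B\"acklund transformation from $\kappa$ to $\tilde\kappa$ \cite{O2,IIS1,LT}.

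The \emph{M\"obius transformations} are generated by $(t,q)\mapsto(1-t,1-q)$ and $(t,q)\mapsto(1/t,q/t)$. They realize all permutations of the values $0,1,\infty$ of $t$. They also realize all permutations of $\kappa_1,\kappa_2,\kappa_3$, and hence of $A,B,C$.

In Manin's form \cite{Ma}, $t$ is the Legendre modulus of $\C/(\Z+\tau\Z)$, and $q$ is the Legendre abscissa of a point $\xi(\tau)$. The equation becomes
$$\frac{d^2\xi}{d\tau^2}=-\frac1{8\pi^2}\sum_{j=0}^3\kappa_j^2\,\wp'(\xi+\omega_j;\tau),\qquad (\omega_j)=\Big(0,\frac12,\frac\tau2,\frac{1+\tau}2\Big).$$
The \emph{Landen transformation} keeps $\xi$ and replaces $\tau$ by $\tau/2$. It matches the solutions for the parameters
\begin{equation}\label{landen}
(\kappa_0,\kappa_1,\kappa_0,\kappa_1)\qquad\text{and}\qquad(2\kappa_0,2\kappa_1,0,0).
\end{equation}
The \emph{quartic folding} $\xi\mapsto2\xi$ keeps $\tau$, and takes the parameter $(s,s,s,s)$ to $(4s,0,0,0)$. It is given by the formula in Theorem \ref{same}(b); see \cite{TOS}.

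All of these transformations preserve the algebraic closure of $\C(t,q,q')$. This proves the ``if'' parts of Theorems \ref{same} and \ref{diff}.

\subsection{Notation and conventions}

In Sections 3 to 5 we fix a family as in Theorem \ref{pairs}. Necessarily $n\ge1$. Let $\bar\Xi$ be the Riemann surface of $K$, and let $\Xi$ be the complement of the points where some $t_j$ is $0$, $1$ or $\infty$. Choose a base point $\zeta_*\in\Xi$ where the germs are defined, and put $\Pi=\pi_1(\Xi,\zeta_*)$.

Let $M_j\to\Xi$ be the pullback by $t_j$ of the phase space of $q_j$. Let $S_j$ be its cubic, with coordinates $x_j,y_j,z_j$, and let $\mu_j:\Pi\to\Gamma$ be the holonomy. The image of $\mu_j$ has finite index, because $t_j$ is not constant. If $t_j=t_k$ we use the same marking, so that $\mu_j=\mu_k$. Functions on $S_j$ are pulled back to the fiber of $M_j$ over $\zeta_*$ without change of notation.

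We fix a non-zero derivation of $K$. It is a multiple of each $d/dt_j$, so Theorem \ref{irr} applies to differential fields that contain $K$.

\section{A criterion for a relation to be unramified}

The map from $M_{t_*}$ to the cubic is transcendental. We therefore need to exclude invariant analytic curves, and not only algebraic ones.

\begin{lemma}\label{nocurve}
No irreducible closed analytic curve $H\subset S_\kappa$ is invariant under a subgroup of finite index in $\Gamma$.
\end{lemma}

\begin{proof}
Some coordinate, say $x$, is non-constant on $H$. Suppose that $T_x^N$ preserves $H$, with $N>0$. Let $\Omega$ be the set of regular values outside $[-2,2]$. It is connected, and on it we choose $|\lambda|>1$. By \eqref{twist}, if $H$ meets the conic over $b\in\Omega$, then it meets it at a point with $1\le|w|\le|\lambda|^{2N}$. So $x(H)\cap\Omega$ is closed in $\Omega$. It is also open and non-empty, so it equals $\Omega$.

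Now let $b$ tend from the upper half plane to a regular value $2\cos\theta$, with $\theta/\pi$ real and irrational. The same bound shows that $H$ meets the limiting conic. There $T_x^N$ is an irrational rotation. So $H$ contains a circle in this conic, and therefore equals the conic. This contradicts the choice of $x$.
\end{proof}

The family $(q_j)$ is a leaf in the fiber product $M_0\times_\Xi\dots\times_\Xi M_n$. Let $\cZ$ be its Zariski closure. This is an irreducible variety tangent to the flow, so it is a union of leaves. By Theorem \ref{irr} and the minimality of the family, $\cZ$ has relative dimension $2n$ over $\Xi$. It dominates the product of any proper subset of the factors.

By Theorem \ref{flow}(ii), $\cZ\to\Xi$ is analytically locally trivial. Since $\cZ$ is irreducible, $\Pi$ permutes the irreducible components of its fiber over $\zeta_*$ transitively. Let $Z$ be a component that contains the initial point of our leaf. Then $Z$ has dimension $2n$, it dominates each proper subproduct of the fibers, and it is invariant under a subgroup $\Pi'\subset\Pi$ of finite index. In particular, each pencil of each $S_j$ is a non-constant holomorphic function on $Z$.

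For $0\le k\le n$, let $Y_k$ be the product of the smooth loci of the $S_j$ with $j\ne k$. By Theorem \ref{flow}(iii), it is an open subset of the product of the corresponding fibers.

\begin{proposition}\label{cover}
There is a $\Pi$-invariant closed analytic subset $E_k\subset Y_k$ of codimension at least $2$, such that the part $Z_k$ of $Z$ over $Y_k\setminus E_k$ is a finite unramified covering of $Y_k\setminus E_k$.
\end{proposition}

\begin{proof}
Let $\mathcal N$ be the fiber product of the $M_j$ with $j\neq k$. The projection $\cZ\to\mathcal N$ is dominant and generically finite. Let $\mathcal E\subset\mathcal N$ be the set of points that have no classical neighborhood over which the projection is proper and locally biholomorphic.

Embed $\cZ$ densely in a variety that is proper over $\mathcal N$. Then $\mathcal E$ is the image of the union of the boundary and the non-\'etale locus. So $\mathcal E$ is a proper Zariski closed subset. Its definition is analytic, and the flow trivializes the projection over each disk in $\Xi$. So $\mathcal E$ is a union of leaves.

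Consider a component of $\mathcal E$ of codimension one. Its function field is a differential field of transcendence degree $2n-1$ over $K$. It is generated by $n$ solutions, one in each $M_j$ with $j\neq k$. Suppose that each of these had transcendence degree $0$ or $2$ over $K$. Adjoining them one at a time, Theorem \ref{irr} would make the total even. Hence one of them has transcendence degree $1$. This means that the component lies over an invariant divisor of some $M_j$.

The fiber of that divisor is a finite union of irreducible curves, each invariant under a subgroup of finite index. The Riemann--Hilbert map is proper, so the image of such a curve is a point or a closed analytic curve. By Lemma \ref{nocurve} it is a point. That point is singular, by Theorem \ref{flow}(iii). So our component does not meet $Y_k$.

Thus $E_k=\mathcal E\cap Y_k$ has codimension at least $2$. Over its complement the fiber of $\cZ$ is a finite unramified covering, and $Z_k$ is a non-empty union of connected components of this covering.
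\end{proof}

The set $Z_k$ is open and dense in $Z$. For a pencil $f$ of $S_k$ and a point $p\in Y_k\setminus E_k$, put
\begin{equation}\label{char}
\chi_f(p;X)=\prod_{\tilde p\in Z_k\text{ over }p}\big(X-f(\tilde p)\big).
\end{equation}
By Hartogs' theorem, the coefficients of $\chi_f$ extend holomorphically to $Y_k$.

\section{Two lemmas on a Dehn twist}

\subsection{The eigenvalues}

Fix a pencil $f_0$ of $S_0$. The twist $T_{f_0}$ is represented by a path in $\mathbb T$ that runs towards a puncture, circles it, and returns. We may take the path to avoid the branch values of $t_0$ and the finite set $t_0(\bar\Xi\setminus\Xi)$. Lift its first part to $\Xi$, and circle the corresponding point of $\bar\Xi\setminus\Xi$ a suitable number of times. This gives $\gamma\in\Pi'$ with
$$\mu_j(\gamma)=T_{f_j}^{N_j}\qquad(0\le j\le n)$$
for some pencils $f_j$ and integers $N_j$, where $N_0\ne0$. Here $N_j=0$ if $t_j$ does not take the value $0$, $1$ or $\infty$ at that point. If $t_j=t_0$, then $f_j$ is the same pencil as $f_0$, regarded on $S_j$. Call $j$ \emph{active} if $N_j\neq0$. Write $f_j=2\cos\theta_j$ and $\lambda_j=e^{\ii\theta_j}$, and let $w_j$ be the coordinate on the conics.

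\begin{lemma}\label{eigen}
On some non-empty open subset of $Z$, and for suitable branches,
$$\theta_0=\sum_{j=1}^n\rho_j\theta_j+c,$$
where $c\in\C$ and the $\rho_j$ are rational and not all zero.
\end{lemma}

\begin{proof}
Let $b$ denote the values of $f_j$ for the active $j\geq1$, together with the points of $S_j$ for the other $j\ge1$. Let $b$ range over a small ball $U$ in which the values of the active $f_j$ are regular. The part of $Y_0$ over $U$ is $U\times(\C^*)^a$, where $a$ is the number of active $j\ge1$. On it, $\gamma$ fixes $b$ and multiplies each active $w_j$ by $\lambda_j^{2N_j}$.

Every holomorphic function on $U\times(\C^*)^a$ has a Laurent expansion $\sum_m h_m(b)w^m$. On the mode $w^m$, the element $\gamma$ has eigenvalue
$$\Lambda_m=\prod_j\lambda_j^{2N_jm_j}.$$
These eigenvalues are distinct functions of $b$ for distinct $m\in\Z^a$. In particular, a $\gamma$-invariant function depends only on $b$.

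Since $\gamma$ preserves $f_0$, this applies to the coefficients of $\chi_{f_0}$. Shrink $U$ so that the distinct roots of $\chi_{f_0}$ are holomorphic functions of $b$ that never collide. Let $h(b)$ be one of them, of multiplicity $e$. It is not constant, because $f_0$ is non-constant on the irreducible variety $Z$. So we may shrink $U$ again to make $h(b)$ a regular value, and choose $\theta_0(b)$ with $2\cos\theta_0=h$.

Over $U$, the points of $Z_0$ where $f_0=h(b)$ form a $\gamma$-invariant covering of degree $e$. Let $\nu$ be the product of $w_0$ over its sheets. This function is holomorphic and non-zero off $E_0$, so it extends to $U\times(\C^*)^a$. By \eqref{twist},
$$\nu\circ\gamma=\lambda_0^{2N_0e}\,\nu .$$
Some Laurent coefficient of $\nu$ is non-zero. For its index $m$ we get $\lambda_0^{2N_0e}=\Lambda_m$ on $U$. Now take logarithms. We have $m\neq0$ because $\lambda_0$ is not constant.
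\end{proof}

\subsection{The fibers over $\pm2$}

The angle $\theta$ is branched along a reduced fiber $f=\pm2$, while the covering of Proposition \ref{cover} is not. This restricts the possible linear relations between angles.

\begin{lemma}\label{reflect}
Let $f_j=2\cos\theta_j$ be any pencils, and let $k\neq l$. Suppose that on a non-empty open subset of $Z$,
\begin{equation}\label{linear}
\theta_k=\rho\,\theta_l+\sum_{j\ne k,l}\rho_j\theta_j+c
\end{equation}
with rational coefficients and $\rho\ne0$. If $S_l$ is not the Cayley cubic, then:
\begin{enumerate}
\item[a)] every $\rho_j$ is zero, and $2\rho\in\Z$;
\item[b)] $\rho\in\Z$ if both fibers $f_l=\pm2$ are reduced;
\item[c)] $c\in\pi\Z$ if $\rho\in\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $R$ be the right side of \eqref{linear}. Consider the pairs $(p,(\theta_j)_{j\ne k})$ such that $p\in Y_k$ and each $f_j(p)=2\cos\theta_j$ is a regular value. They form a $(\C^*)^n$-bundle over the complement of a proper analytic subset of $\C^n$, and hence a connected manifold. The function $\chi_{f_k}(p;2\cos R)$ vanishes on an open subset of this manifold. So it vanishes identically.

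Let $\theta^*\in\pi\Z$ be any angle for which the fiber $f_l=2\cos\theta^*$ is reduced. Such an angle exists, and then so does every angle in $\theta^*+2\pi\Z$. The set $E_k$ contains no divisor. So we can choose $p^*\in Y_k\setminus E_k$ whose $l$-th coordinate is a generic point of this fiber, and at which the other $f_j$ take regular values. Near $p^*$ there are local coordinates that include $f_l$ and the $\theta_j$ with $j\neq k,l$.

Put $\sigma=\theta_l-\theta^*$. Then $f_l=2\cos\theta^*\cos\sigma$ is even in $\sigma$. Thus $\sigma$ is a coordinate on the double cover of a neighborhood of $p^*$ branched along the fiber. By Proposition \ref{cover}, $\chi_{f_k}$ splits near $p^*$ into linear factors with holomorphic roots. These roots are even in $\sigma$, and $2\cos R$ is one of them. Write
$$R=\rho\sigma+R^*,\qquad R^*=\rho\theta^*+\sum_{j\neq k,l}\rho_j\theta_j+c .$$
Evenness says that $\sin(\rho\sigma)\sin R^*=0$ identically, so $R^*$ is a constant in $\pi\Z$. Therefore every $\rho_j$ vanishes, and
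$$\rho\theta^*+c\in\pi\Z .$$
Replacing $\theta^*$ by $\theta^*+2\pi$ gives (a). If both fibers are reduced, we may replace it by $\theta^*+\pi$, which gives (b). Part (c) follows from the same formula.
\end{proof}

\section{Proof of Theorem \ref{pairs}}

Suppose that some equation is not of Picard type, and number it $0$. Let $f$ be a pencil of $S_0$. In Lemma \ref{eigen}, choose $k\ge1$ with $\rho_k\neq0$, solve for $\theta_k$, and apply Lemma \ref{reflect} with $l=0$. We obtain a pencil $\tilde f$ of $S_k$ and a local relation
\begin{equation}\label{binary}
f=2\cos\theta,\qquad \tilde f=2\cos(\rho\theta+c),\qquad 2\rho\in\Z,\quad\rho>0 .
\end{equation}
These formulas parametrize a closed algebraic curve in $\C^2$. Since $Z$ is irreducible, $(f,\tilde f)$ maps all of $Z$ into this curve.

\medskip\noindent\emph{Step 1: $n=1$.}
Take $f=x_0,y_0,z_0$, and call the resulting indices $k_x,k_y,k_z$. Near a generic point of $Z$ we can use $Y_0$ for local coordinates. Then $x_0$ is a non-constant function of the factor $k_x$ alone, and similarly for $y_0$ and $z_0$.

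If the three indices are not all equal, then one of them, say $k_z$, differs from both others. Moving in that factor changes $z_0$ continuously while $x_0$ and $y_0$ stay fixed. This is impossible, because $F$ is monic in $z$.

So all three indices equal some $k$, and the point of $S_0$ is locally a function of the point of $S_k$. Hence $Z$ does not dominate the product of the factors $0$ and $k$. This pair is therefore not a proper subset of the factors, and $n=1$.

\medskip\noindent\emph{Step 2: $S_1$ is not the Cayley cubic.}
Suppose that it is. By \eqref{binary}, each of $x_0,y_0,z_0$ is locally twice the cosine of an affine function of the Cayley parameters, with real linear part. Any two of them are independent. So after an affine change of variables,
$$x_0=2\cos u,\qquad y_0=2\cos v,\qquad z_0=2\cos(au+bv+c),\qquad a,b>0 .$$
Expand the identity $F(x_0,y_0,z_0)=0$ in exponentials. The frequency $(a+1,b+1)$ occurs exactly once in $x_0y_0z_0$, with coefficient $e^{\ii c}$. It can cancel only against the frequency $(2a,2b)$ of $z_0^2$, which has coefficient $e^{2\ii c}$. Thus $a=b=1$ and $e^{\ii c}=-1$.

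The frequencies $(1,0)$, $(0,1)$ and $(1,1)$ now occur only in the linear terms, so $A=B=C=0$. The constant term gives $D=6+2\cos c=4$. So $S_0$ is the Cayley cubic, contrary to our assumption. \qed

\section{Proof of Theorem \ref{same}}

Let $q$ and $\tilde q$ be dependent. We use the preceding sections with $n=1$ and $t_0=t_1=t$. Write $S$ and $\tilde S$ for the cubics, and put a tilde on everything that belongs to $\tilde S$. Since $\mu_0=\mu_1$, the relation \eqref{binary} pairs $x$ with $\tilde x$, $y$ with $\tilde y$, and $z$ with $\tilde z$. Call the three multipliers $\rho_x,\rho_y,\rho_z$.

\medskip\noindent\emph{Step 1: the multipliers are equal.}
Fix real numbers $u,v>0$ and let $L\to\infty$. By Proposition \ref{cover}, the image of $Z$ contains points of $S$ with $|x|\sim e^{uL}$, $|y|\sim e^{vL}$ and $z\sim-xy$. By \eqref{binary}, the corresponding $|\tilde x|,|\tilde y|,|\tilde z|$ have the orders $e^{aL},e^{bL},e^{dL}$, where
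$$(a,b,d)=\big(\rho_xu,\ \rho_yv,\ \rho_z(u+v)\big).$$
The equation of $\tilde S$ requires the maximum of $2a$, $2b$, $2d$ and $a+b+d$ to be attained at least twice. Since $a,b,d>0$, this means that one of $a,b,d$ is the sum of the other two. This holds for all $u,v>0$, so one of the three linear conditions holds identically. The only one that can is $d=a+b$. Hence $\rho_x=\rho_y=\rho_z$, and we call this number $\rho$.

Lemma \ref{reflect} applies on both sides, so $2\rho$ and $2/\rho$ are integers. After interchanging the solutions if necessary, $\rho$ is $1$ or $2$. By Lemma \ref{reflect}(c), the three constants $c$ lie in $\pi\Z$.

\medskip\noindent\emph{Step 2: the case $\rho=1$.}
On $Z$ we have $(\tilde x,\tilde y,\tilde z)=(\eps_1x,\eps_2y,\eps_3z)$ for some signs. The polynomial $\tilde F(\eps_1x,\eps_2y,\eps_3z)$ vanishes on $S$, so it equals $F$. The cubic term shows that the sign change is even. It carries the monodromy point of $q$ to that of $\tilde q$. By Section \ref{trans}, some B\"acklund transform of $q$ has the same parameter and monodromy point as $\tilde q$. So it equals $\tilde q$, and (a) holds.

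\medskip\noindent\emph{Step 3: the case $\rho=2$.}
On $Z$ we have
$$(\tilde x,\tilde y,\tilde z)=\big(\eps_1(2-x^2),\ \eps_2(2-y^2),\ \eps_3(2-z^2)\big).$$
Substitute this into $\tilde F$. The result is a polynomial $G$ of degree $6$ that vanishes on $S$ and is even in each variable. So each of the eight polynomials $F(\pm x,\pm y,\pm z)$ divides $G$. Unless $A=B=C=0$, at least four of them are distinct, and then they are pairwise non-proportional irreducible cubics. This is too many for the degree of $G$.

Hence $A=B=C=0$, and $G$ is a constant multiple of $(x^2+y^2+z^2-D)^2-x^2y^2z^2$. In the variables $(x',y',z')=(2-x^2,2-y^2,2-z^2)$, the last polynomial is
\begin{equation}\label{foldcubic}
x'^2+y'^2+z'^2+x'y'z'-(8-2D)(x'+y'+z')-\big(8-(6-D)^2\big).
\end{equation}
So the sign change is even. The monodromy point of $\tilde q$ is obtained from that of $q$ by the map
$$\delta(x,y,z)=(2-x^2,2-y^2,2-z^2),$$
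followed by an even sign change. The map $\delta$ also appears in \cite{CL,MV}. Note that $D\neq4$, since $q$ is not of Picard type.

It remains to identify $\delta$ with the folding. Choose $s$ with $D=4\cos^22\pi s$. The parameter $(s,s,s,s)$ has cubic $S$. So $q$ has a B\"acklund transform $r$ with this parameter and the same monodromy point. Let $\hat r$ be the folding of $r$. Its parameter is $(4s,0,0,0)$, whose cubic is \eqref{foldcubic}.

The transcendents $r$ and $\hat r$ are dependent, so the analysis above applies to them. The linear coefficients of \eqref{foldcubic} are non-zero. This excludes Step 2, and it excludes Step 3 with the roles reversed. It also forces the sign change in Step 3 to be trivial. So the monodromy point of $\hat r$ is the image under $\delta$ of that of $r$. The monodromy points of $\hat r$ and $\tilde q$ thus differ by an even sign change. As in Step 2, $\tilde q$ is a B\"acklund transform of $\hat r$, and (b) holds. \qed

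\begin{proof}[Proof of Corollary \ref{one}]
For two solutions of one equation, Step 3 cannot occur, because exactly one of its two cubics has $A=B=C=0$. So the transcendents that are dependent with $q$ are its B\"acklund transforms by the even sign changes that fix $(A,B,C)$. The group of these has order $1$, $2$ or $4$ in the three cases of the corollary. A non-trivial element gives a non-trivial birational map of $M$ over $\mathbb T$, and such a map moves every Zariski dense leaf. This proves the counts. The first assertion then follows from Theorem \ref{pairs}.
\end{proof}

\begin{remark}
The proof of Theorem \ref{pairs} uses only the variety $\cZ$. So it applies to solutions in any differential field that contains $\C(t)$. For two solutions of one equation, Step 2 shows that $Z$ is the graph of a sign change over the smooth locus. In the language of differentially closed fields, the generic type of every sixth Painlev\'e equation that is not of Picard type is therefore geometrically trivial and $\omega$-categorical.
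\end{remark}

\section{Tools for changing the variable}

Call a cubic \emph{primitive} if all six fibers $x=\pm2$, $y=\pm2$ and $z=\pm2$ are reduced. Then the fibers over $\pm2$ of every pencil are reduced. By \eqref{double}, B\"acklund and M\"obius transformations preserve this property.

\begin{lemma}\label{primitive}
Every transcendent that is not of Picard type is joined, by a chain as in Theorem \ref{diff}, to a transcendent whose cubic is primitive.
\end{lemma}

\begin{proof}
Suppose that the cubic has a double fiber. After a B\"acklund and a M\"obius transformation, this fiber is $y=2$. By \eqref{double}, we then have $A=C=2u$ and $D=4-2B-u^2$ for some $u$.

Choose $a_0$ and $a_1$ with $a_0+a_1=u$ and $a_0a_1=B-4$. Choose $\kappa_0$ and $\kappa_1$ with $a_0=-2\cos2\pi\kappa_0$ and $a_1=2\cos2\pi\kappa_1$. The parameter $(2\kappa_0,2\kappa_1,0,0)$ has the given cubic, so a B\"acklund transformation brings us to it. Now use \eqref{landen} to pass to $(\kappa_0,\kappa_1,\kappa_0,\kappa_1)$. The linear coefficients of the new cubic are
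$$\big(4\cos^2\pi\kappa_1-4\cos^2\pi\kappa_0,\ 0,\ 0\big)=(u,0,0).$$
The new equation is not of Picard type, by Theorem \ref{pairs}.

If the new cubic is not primitive, repeat the construction. By \eqref{double}, two of the coefficients $u,0,0$ equal $\pm2u'$, where $u'$ is the new value of $u$. So $u'=0$, and the third cubic has $A=B=C=0$. By \eqref{double}, such a cubic has a double fiber only if $D=4$. Theorem \ref{pairs} excludes this, so the third cubic is primitive.
\end{proof}

\begin{lemma}\label{variable}
Suppose that $q_0(t_0)$ and $q_1(t_1)$ are dependent transcendents whose cubics are primitive. Then $t_1$ is the image of $t_0$ under a fractional linear map that permutes $0,1,\infty$.
\end{lemma}

\begin{proof}
Take $f=x_0,y_0,z_0$ in \eqref{binary}. Lemma \ref{reflect}(b), applied on both sides, shows that $\rho$ and $1/\rho$ are integers. So $\rho=1$, and $c\in\pi\Z$ by Lemma \ref{reflect}(c). Thus each coordinate of $S_0$ agrees on $Z$, up to sign, with a pencil of $S_1$. The same holds with the two surfaces interchanged.

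Pencils are polynomials, and $Z$ dominates both surfaces. So the image of $Z$ lies in the graph of an algebraic isomorphism $\phi:S_0\to S_1$. Since $Z$ is $\Pi'$-invariant,
$$\phi\,\mu_0(\gamma)\,\phi^{-1}=\mu_1(\gamma)\qquad(\gamma\in\Pi').$$

Suppose that $x_0=\pm\tilde f\circ\phi$. Then $\phi$ maps a generic conic of $x_0$ isomorphically to a conic of $\tilde f$. Such an isomorphism has the form $\tilde w=\mathrm{const}\cdot w^{\pm1}$, and $\tilde\lambda^2=\lambda^{\pm2}$. By \eqref{twist}, $\phi T_x\phi^{-1}=T_{\tilde f}^{\pm1}$. The same holds for $T_y$ and $T_z$, and for $\phi^{-1}$.

The actions of $\Gamma$ are faithful, so conjugation by $\phi$ defines an automorphism $\psi$ of $\Gamma$. It permutes the conjugacy classes of $T_x,T_y,T_z$ up to inversion. We have $\mu_1=\psi\mu_0$ on $\Pi'$. Roots in a free group are unique, so this holds on all of $\Pi$.

Consider a small loop about a point $\zeta\in\bar\Xi\setminus\Xi$. If $t_j$ takes the value $0$, $1$ or $\infty$ at $\zeta$ with multiplicity $N$, then $\mu_j$ sends the loop to a conjugate of $T_x^{\pm N}$, $T_y^{\pm N}$ or $T_z^{\pm N}$ respectively. Otherwise it sends the loop to the identity. These possibilities are distinguished in the abelianization of $\Gamma$.

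So after a fractional linear permutation of $0,1,\infty$, the functions $t_0$ and $t_1$ take each of these three values at the same points, with the same multiplicities. Then $t_1/t_0$ and $(t_1-1)/(t_0-1)$ are both constant. Since $t_0$ is not constant, this forces $t_1=t_0$.
\end{proof}

\section{Proof of Theorem \ref{diff}}

Let $q_0(t_0)$ and $q_1(t_1)$ be dependent. Apply Lemma \ref{primitive} to each, and replace $K$ by a finite extension that contains the new independent variables. The two new transcendents are still dependent, and their cubics are primitive.

By Lemma \ref{variable}, a M\"obius transformation makes the two variables equal. Theorem \ref{same} now applies. Its case (b) does not occur, because the cubic \eqref{foldcubic} satisfies \eqref{double} with $u=4-D$ and so is not primitive. The two transcendents are therefore related by a B\"acklund transformation, which completes the chain. \qed

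\end{document}
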